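\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\EE{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\DD{\mathbb{D}}
\newcommand\HH{\mathsf{H}}
\newcommand\ep{\varepsilon}

\title{The Junction Exponents of Random Transverse-Field Ising Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the ground state of $M\ge3$ random transverse-field Ising chains joined at a common site.
Juh\'asz predicted, by the strong-disorder renormalization group, that the magnetization at the junction
vanishes continuously at the critical point, with an exponent depending only on $M$.
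We prove this for disorder laws whose fields can be arbitrarily small, including the uniform and power laws.
If $\theta_M$ is the smallest zero of the Charlier polynomial of degree $M$ with parameter $1$,
then the mean magnetization is $L^{-\theta_M/2+o(1)}$ for critical arms of length $L$,
and $\delta^{\theta_M+o(1)}$ for infinite arms at distance $\delta$ from criticality on the ordered side.
The main tool is a multiscale estimate for an interacting junction of free fermions with arbitrary spectral measures.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The random transverse-field Ising chain is the quantum counterpart of the layered model of McCoy and Wu \cite{MW},
and it is the basic example of a critical point governed by strong disorder.
Fisher \cite{Fisher} analysed it by a renormalization procedure that successively eliminates the largest coupling.
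According to this analysis, the mean magnetization induced by a boundary at distance $L$ is of order $L^{-1/2}$
at the end of a critical chain (see also \cite{IR}), and of order $L^{-(3-\sqrt5)/4}$ in its interior.

These are the cases $M=1$ and $M=2$ of a star with $M$ arms.
For $M\ge3$ the model is no longer a system of free fermions.
Without disorder, the junction is then expected to be magnetized at the critical point \cite{Cardy,ITB}.
Duminil-Copin, Garban and Tassion \cite{DGT} proved this for three classical half-planes
with a strong coupling along their common line,
and Bj\"ornberg \cite{Bjornberg} showed that the junction does not move the critical point of the quantum model.
With disorder the prediction is the opposite.
Juh\'asz \cite{Juhasz} calculated the scaling dimension of the junction spin by Fisher's procedure,
and found that it is positive for every $M$, so that the transition stays continuous (see also \cite{Monthus}).
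This calculation is not rigorous, and to our knowledge no proof was available for any $M\ge3$.
Our purpose is to give one.

We use the following notation for the model.

\begin{definition}
Given positive integers $L_1,\dots,L_M$ and positive numbers $J_{a,n}$, $h_{a,n}$, $h_0$, we put
\begin{equation}\label{eq:H}
H=-h_0\sigma^x_0-\sum_{a=1}^M\Big(\sum_{n=1}^{L_a}J_{a,n}\sigma^z_{a,n-1}\sigma^z_{a,n}
+\sum_{n=1}^{L_a-1}h_{a,n}\sigma^x_{a,n}\Big),
\end{equation}
where $\sigma^x,\sigma^z$ are Pauli matrices, $\sigma^z_{a,0}=\sigma^z_0$ and $\sigma^z_{a,L_a}=1$.
The ground state is unique by the Perron--Frobenius theorem.
The \emph{junction magnetization} $m$ is the expectation of $\sigma^z_0$ in this state.
\end{definition}

\begin{definition}\label{def:disorder}
Let all couplings be independent, the $J_{a,n}$ being distributed as $J$, and $h_0$ and the $h_{a,n}$ as $h$.
We call the disorder \emph{critical} if $J$ and $h$ are positive and bounded, and
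\begin{enumerate}
\item[(a)] $\EE[J^{-s}+h^{-s}]<\infty$ for some $s>0$;
\item[(b)] $\EE\log J=\EE\log h$;
\item[(c)] $\PP(h<\eta)>0$ for every $\eta>0$.
\end{enumerate}
For $\delta\ge0$, we write $m_L(\delta)$ for the junction magnetization when all arms have length $L$
and all fields are multiplied by $e^{-\delta}$.
It is nonincreasing in $L$, and its limit is denoted by $m_\infty(\delta)$.
\end{definition}

For $y>0$, let $\theta_M(y)$ be the smallest zero of the Charlier polynomial
\begin{equation}\label{eq:Charlier}
C_M(\theta;y)=\sum_{k=0}^M\binom Mk(-\theta)_k\,y^{-k},
\qquad (z)_k=z(z+1)\cdots(z+k-1),
\end{equation}
and put $\theta_M=\theta_M(1)$. This number is positive. Our main result is the following.

\begin{theorem}\label{thm:main}
For $M\ge3$ and any critical disorder, we have
\begin{enumerate}
\item[(1)] $\EE\,m_L(0)=L^{-\theta_M/2+o(1)}$ as $L\to\infty$;
\item[(2)] $\EE\,m_\infty(\delta)=\delta^{\theta_M+o(1)}$ as $\delta\downarrow0$.
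\end{enumerate}
In particular $m_\infty(0)=0$ almost surely.
\end{theorem}

\begin{example}
\begin{enumerate}
\item[(1)] The disorder is critical if $J$ and $h$ both have the density $\alpha u^{\alpha-1}$ on $(0,1]$, where $\alpha>0$.
\item[(2)] We have $C_3(\theta;1)=1-8\theta+6\theta^2-\theta^3$ and
$C_4(\theta;1)=1-24\theta+29\theta^2-10\theta^3+\theta^4$.
Hence $\theta_3\approx0.1392$ and $\theta_4\approx0.0440$.
\item[(3)] The proof also applies to $M=2$. There $C_2(\theta;1)=1-3\theta+\theta^2$,
which gives Fisher's value $\theta_2=(3-\sqrt5)/2$.
\end{enumerate}
\end{example}

The calculation of the exponents at the level of the renormalization procedure is due to Juh\'asz,
and we claim no novelty for their values.
The exponent $(3-\sqrt5)/2$ was obtained rigorously in related problems for one-dimensional random media
by Cheliotis \cite{Cheliotis} and Devulder \cite{Devulder}.
The new part of our work is the passage from the random potential to the interacting ground state.
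We add the fermionic modes in order of decreasing energy,
as in Wilson's treatment of impurities \cite{Wilson} and the rigorous schemes of \cite{BFS,Pizzo}.
At each stage the remaining modes of an arm are replaced by one complex variable,
and the symmetry of the junction in these variables controls the errors.

The paper is arranged as follows.
Section~2 rewrites \eqref{eq:H} as a junction of free fermions and estimates the modes of each arm
(see Proposition~\ref{prop:dual} and Lemma~\ref{lem:modes}).
Section~3 gives deterministic criteria for the junction to be magnetized or not
(see Propositions~\ref{prop:order} and \ref{prop:disorder}).
Section~4 solves a persistence problem for $M$ Brownian motions in terms of Charlier polynomials
(see Proposition~\ref{prop:persist}).
These results are combined in Section~5 to prove Theorem~\ref{thm:main}.
The standard facts that we quote are stated in Appendix~A.

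\section{Reduction to fermionic modes}

In this section the couplings are fixed.
Multiplying $H$ by a constant, we assume from now on that they are all at most $1/5$.

\subsection{The junction Hamiltonian}

\begin{definition}
Let $1>\omega_{a,1}\ge\dots\ge\omega_{a,L_a}>0$ and $u_{a,i}\in\mathbb R$ be given for $1\le a\le M$.
We call $(a,i)$ a \emph{mode} of energy $\omega_{a,i}$ and amplitude $u_{a,i}$.
To each mode we attach a copy of $\mathbb C^2$ with Pauli matrices $X_{a,i},Y_{a,i},Z_{a,i}$, and we put
$$
\kappa_a=\sum_iu_{a,i}Z_{a,1}\cdots Z_{a,i-1}X_{a,i},\qquad P_a=\prod_iZ_{a,i}.
$$
The \emph{junction Hamiltonian} with parameter $h$ is
$$
\HH=\sum_{a,i}\omega_{a,i}\frac{1-Z_{a,i}}2-h\,\kappa_1\cdots\kappa_M .
$$
The \emph{vacuum} is the unit vector on which all $Z_{a,i}$ equal $1$. We also put
$r_a(E)=\big(\sum_{i:\,\omega_{a,i}<E}u_{a,i}^2\big)^{1/2}$.
\end{definition}

Note that the summands of $\kappa_a$ anticommute with each other and with $P_a$,
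while operators belonging to different arms commute.

For an arm of length $L$ (we drop the index $a$), let $B$ be the $L\times L$ bidiagonal matrix with
$B_{n,n}=J_n$ and $B_{n,n+1}=-h_n$.
Take a singular value decomposition $B=O'\,\mathrm{diag}(s_1,\dots,s_L)\,{}^t\!O$ with $s_1\ge\dots\ge s_L$, and put
\begin{equation}\label{eq:data}
\omega_i=2s_i\in(0,1),\qquad u_i=O_{1,i}.
\end{equation}
The next proposition combines the usual duality with the diagonalization of Lieb, Schultz and Mattis \cite{LSM}.
A related fermionic description of pure junctions is used in \cite{Tsvelik}.

\begin{prop}\label{prop:dual}
For the data \eqref{eq:data} and $h=h_0$, the ground state of $\HH$ is unique, and $m$ is the expectation of $P_1$ in it.
\end{prop}

\begin{proof}
Use the bond variables $Z_{a,n}=\sigma^z_{a,n-1}\sigma^z_{a,n}$ as coordinates.
Their only constraint is that the products $P_a=\prod_nZ_{a,n}$ coincide, the common value being $\sigma^z_0$.
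Thus $H$ is the restriction to the subspace $P_1=\dots=P_M$ of
$$
\sum_aH_a-h_0X_{1,1}\cdots X_{M,1},\qquad
H_a=-\sum_{n\le L_a}J_{a,n}Z_{a,n}-\sum_{n<L_a}h_{a,n}X_{a,n}X_{a,n+1}.
$$
By the Perron--Frobenius theorem in the eigenbasis of the $X$'s, the unrestricted operator has a unique ground state,
with positive coordinates.
The $P_aP_b$ are permutation matrices commuting with this operator. Hence they fix the ground state, which therefore lies in the above subspace.

On one arm put $\gamma_n=Z_1\cdots Z_{n-1}X_n$ and $\gamma'_n=Z_1\cdots Z_{n-1}Y_n$.
Then $H_a=\sqrt{-1}\sum_{n,k}B_{n,k}\gamma_k\gamma'_n$ and $X_1=\gamma_1$.
Since $\det B>0$, the transformation $O\oplus O'$ of the $\gamma$'s and $\gamma'$'s has determinant $1$.
It is therefore implemented by a unitary operator commuting with $P_a$.
This operator takes $H_a$ to $-\sum_is_iZ_i$, and $X_1$ to $\kappa_a$.
\end{proof}

\subsection{Low-lying modes of an arm}

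We regard an arm as an initial segment of an infinite sequence of couplings, and define
$$
V(n)=\sum_{k=1}^n\log\frac{h_k}{J_k},\qquad
A(n)=\sum_{0\le k\le l<n}J_{l+1}^{-2}e^{2V(l)-2V(k)},
$$
$$
d(\Gamma)=\max\{-V(n): n\ge0,\ A(n)\le e^{2\Gamma}\}\qquad(\Gamma\ge0).
$$
The maximum exists because $A(n)\ge n$.
The function $d$ is nonnegative and nondecreasing.
Both $V(n)$ and $A(n)$ are nondecreasing in the fields and nonincreasing in the bonds,
so $d(\Gamma)$ has the opposite monotonicity.

\begin{lemma}\label{lem:modes}
For an arm of length $L$, we have
\begin{enumerate}
\item[(1)] $r(e^{-\Gamma})\le2e^{-d(\Gamma)}$. If $A(L)\le e^{2\Gamma}$, then no mode has energy below $e^{-\Gamma}$.
\item[(2)] For $0\le b<L$, put $A'(b)=\sum_{b\le l<k<L}J_{l+1}^{-2}e^{2V(l)-2V(k)}$. Then
$$
\omega_i^{-2}\le\max\{A(b),A'(b)\}\quad(i<L),\qquad
\omega_L\le e^{V(b)-V(L-1)},\qquad
u_L^{-2}\le\sum_{n=0}^{L-1}e^{-2V(n)}.
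$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\pi(n)=e^{-2V(n)}$ and $\nu(n)=J_{n+1}^2\pi(n)$.
Write a vector $f\in\mathbb R^L$ as $f_{n+1}=e^{-V(n)}g(n)$, and set $g(L)=0$. Then
\begin{equation}\label{eq:forms}
|f|^2=\sum_{n<L}\pi(n)g(n)^2,\qquad |Bf|^2=\sum_{n<L}\nu(n)\big(g(n)-g(n+1)\big)^2 .
\end{equation}
So the equation ${}^t\!BBf=s^2f$ is equivalent to
\begin{equation}\label{eq:eigen}
\nu(l)\big(g(l)-g(l+1)\big)=s^2\sum_{k\le l}\pi(k)g(k)\qquad(0\le l<L).
\end{equation}

(1) We use the classical Chebyshev--Markov argument. Define a sequence of polynomials by
$$
\varphi_n(\lambda)=1-\lambda\sum_{0\le k\le l<n}\frac{\pi(k)}{\nu(l)}\varphi_k(\lambda).
$$
By \eqref{eq:eigen}, the $i$th column of $O$ corresponds to $g(n)=u_i\varphi_n(s_i^2)$, and $\varphi_L(s_i^2)=0$.
Since the rows of $O$ are unit vectors, we have
\begin{equation}\label{eq:orth}
\sum_iu_i^2\varphi_n(s_i^2)^2=e^{2V(n)}\qquad(n<L).
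\end{equation}
Suppose that $A(n)\le e^{2\Gamma}$ and $\omega_i<e^{-\Gamma}$.
Then $s_i^2A(n)\le1/4$, and induction on $k$ gives $3/4\le\varphi_k(s_i^2)\le1$ for $k\le n$.
This is impossible if $n\ge L$. If $n<L$, it follows from \eqref{eq:orth} that $r(e^{-\Gamma})\le2e^{V(n)}$.

(2) If $g(b)=0$, write each $g(k)$ as a sum of increments between $k$ and $b$ and apply the Cauchy--Schwarz inequality.
We obtain $|f|^2\le\max\{A(b),A'(b)\}|Bf|^2$, and the first bound follows from the min-max principle.
Taking $g=1$ on $\{0,\dots,L-1\}$ gives $s_L^2\le\nu(L-1)/\pi(b)$, which implies the second bound.
The eigenvector for $s_L^2$ can be chosen positive, and then $g$ is decreasing by \eqref{eq:eigen}.
Hence $1\le u_L^2\sum_{n<L}\pi(n)$.
\end{proof}

\section{Multiscale analysis of the junction}

In this section we consider a junction Hamiltonian with arbitrary energies and amplitudes.
All constants depend only on $M$ unless stated otherwise. In particular they do not depend on the number of modes.
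We put
$$
E_j=e^{-j^2},\qquad \tau_j=2/E_j,\qquad r_{a,j}=r_a(E_j)\qquad(j\ge0).
$$
We shall prove the following two criteria.

\begin{prop}\label{prop:order}
For $0<\ep<1$ and $b_0\ge0$, there exists $h_*=h_*(M,\ep,b_0)>0$ with the following property.
Suppose that $(d_{a,j})_{j\ge0}$ are nondecreasing sequences such that, for all $a$ and $j$,
$$
r_{a,j}\le2e^{-d_{a,j}},\qquad d_{a,j}\ge\ep j^2-b_0,\qquad \sum_{a=1}^Md_{a,j}\ge(1+\ep)j^2-b_0 .
$$
If $0<h\le h_*$, then the ground state of $\HH$ satisfies $\langle P_1\rangle\ge1/2$.
\end{prop}

\begin{prop}\label{prop:disorder}
There exists a constant $C_1$ with the following property. Let $N\ge1$.
Suppose that each arm $a$ has exactly one mode of energy below $E_N$, with amplitude $u_a\ne0$ and energy at most $\omega$.
Let $(q_{a,j})_{0\le j<N}$ be nonincreasing sequences such that $q_{a,j}>r_{a,j}$ and $\prod_aq_{a,j}\le\beta E_{j+1}$.
If $h=e^{-C_1N}/\beta$, then any ground state of $\HH$ satisfies
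$$
\langle P_1\rangle^2\le\frac{4M\omega}{h\,|u_1\cdots u_M|}.
$$
\end{prop}

\subsection{Truncated Hamiltonians}

Let $\mathcal F_j$ be the space of the modes of energy at least $E_j$.
Let $\kappa_a^{(j)}$, $P_a^{(j)}$ and $\HH^{\mathrm{free}}_j$ be the operators $\kappa_a$, $P_a$ and $\HH|_{h=0}$ formed from these modes only.
For $x\in\mathbb C^M$ we define
$$
\HH_j(x)=\HH^{\mathrm{free}}_j-h\prod_{a=1}^M\big(\kappa^{(j)}_a+x_aP^{(j)}_a\big).
$$
Thus $\HH_0(x)=-hx_1\cdots x_M$ on $\mathcal F_0=\mathbb C$, and $\HH_j(0)=\HH$ for large $j$.
We allow $h$ to be complex.
Conjugation by $P_a^{(j)}$ changes the signs of both $h$ and $x_a$.
Hence conjugation by $P^{(j)}_aP^{(j)}_b$, $a\ne b$, changes the signs of $x_a$ and $x_b$.

Let $\kappa'_a$, $P'_a$ and $T$ be the operators $\kappa_a$, $P_a$ and $\HH|_{h=0}$ formed from the modes with energies in $[E_{j+1},E_j)$.
Then we have
\begin{equation}\label{eq:rec}
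\HH_{j+1}(x)=\HH_j(\xi_1,\dots,\xi_M)+T,\qquad \xi_a=\kappa'_a+x_aP'_a .
\end{equation}
The $\xi_a$ commute with each other and with all operators on $\mathcal F_j$. The anticommutation relations give
\begin{equation}\label{eq:xi}
\xi_a^2=\|\kappa'_a\|^2+x_a^2,\qquad \|\kappa'_a\|\le r_{a,j},\qquad
\|[T,\xi_a]\|=\|[T,\kappa'_a]\|\le E_jr_{a,j}.
\end{equation}

\begin{definition}
A \emph{reference operator} at level $j$ is a self-adjoint operator $K\ge0$ on $\mathcal F_j$
that commutes with all $P^{(j)}_aP^{(j)}_b$, has a one-dimensional kernel, and has no spectrum in $(0,E_j/2)$.
Put $\DD(\rho)=\{x:|x_a|<\rho_a\text{ for all }a\}$.
We say that $\HH_j$ is \emph{$\eta$-close to $K$ on $\DD(\rho)$} if there is a holomorphic scalar function $c$ on $\DD(\rho)$,
even in each variable, such that
$$
\big\|e^{-t(\HH_j(x)-c(x))}-e^{-tK}\big\|\le\eta\qquad(x\in\DD(\rho),\ 0\le t\le\tau_j).
$$
\end{definition}

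If $K$ is a reference operator at level $j$, then $K+T$ is one at level $j+1$.
Moreover $K+T$ has no spectrum in $(0,E_{j+1})$, because $E_{j+1}<E_j/2$.

The radii of our polydiscs will be supplied by the following lemma.

\begin{lemma}\label{lem:radii}
Let $(q_{a,j})_{0\le j<N}$ be positive nonincreasing sequences with $\prod_aq_{a,j}\le\beta E_{j+1}$.
Then there are nonincreasing sequences $(\hat\rho_{a,j})_{0\le j\le N}$ such that
$\hat\rho_{a,j+1}\ge q_{a,j}$ and $\prod_a\hat\rho_{a,j}=\beta E_j$.
\end{lemma}

\begin{proof}
Choose $\hat\rho_{a,0}\ge q_{a,0}$ with product $\beta$.
Given $\hat\rho_{a,j}\ge q_{a,j}$, choose $(\hat\rho_{a,j+1})_a$ on the segment from $(\hat\rho_{a,j})_a$ to $(q_{a,j})_a$
so that its product is $\beta E_{j+1}$.
\end{proof}

\subsection{Adding one shell of modes}

Both criteria rest on the next lemma.
It extends the time interval by a large factor $\Lambda$, while the error grows only by a constant factor.

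\begin{lemma}\label{lem:step}
There exists a constant $C_0\ge1$ with the following property. Put $\Lambda=E_j/E_{j+1}=e^{2j+1}$.
Suppose that $\HH_j$ is $\eta$-close to a reference operator $K$ on $\DD(\rho)$, where $C_0\Lambda\eta\le1$,
and that the positive numbers $\rho'_a$ satisfy
$$
r_{a,j}\le\rho'_a\le\rho_a/4,\qquad \prod_a\rho'_a\le\Lambda^{-1}\prod_a\rho_a .
$$
Then $\HH_{j+1}$ is $C_0\eta$-close to $K+T$ on $\DD(\rho')$.
\end{lemma}

\begin{proof}
We choose the unit of time so that $\tau_j=1$. Then $E_j=2$ and $\tau_{j+1}=\Lambda$, and the gap of $K$ is at least $1$.
We may assume that $\eta$ is smaller than a suitable constant and that $\Lambda\eta\le1$.
Let $x\in\DD(\rho')$. All estimates below are in operator norm.

\emph{Step 1.}
Let $F$ be a holomorphic function on $\DD(\rho)$ with values in the operators on $\mathcal F_j$, and suppose that $\|F\|\le\eta$.
Its Taylor coefficients satisfy $\|F_n\|\le\eta\rho^{-n}$ for $n\in\mathbb N^M$.
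Put $\zeta_a=2\rho'_a/\rho_a\le1/2$.
By \eqref{eq:xi}, both $\|\xi_a\|$ and $\|[T,\xi_a]\|$ are at most $\zeta_a\rho_a$.
Hence $F(\xi)=\sum_nF_n\xi^n$ is defined, the substitution $F\mapsto F(\xi)$ is multiplicative, and
$$
\|F_n\xi^n\|+\|[T,F_n\xi^n]\|\le\eta(1+|n|)\zeta^n .
$$
Summing over $n$ and using $\prod_a\zeta_a\le2^M/\Lambda$, we obtain the following.
\begin{enumerate}
\item[(i)] $F(\xi)$ and $[T,F(\xi)]$ are $O(\eta)$.
\item[(ii)] If $F$ is odd in each variable, then they are $O(\eta/\Lambda)$.
\end{enumerate}
Since $\xi_a^2$ is a scalar, we also have
\begin{enumerate}
\item[(iii)] If $F$ is a scalar holomorphic function, even in each variable, then $F(\xi)$ is a scalar.
It is holomorphic and even in each $x_a$.
\end{enumerate}

\emph{Step 2.}
Put $F_t(x)=e^{-t(\HH_j(x)-c(x))}-e^{-tK}$ for $0\le t\le1$, and
$$
G=\HH_j(\xi)-c(\xi),\qquad S_t=e^{-t(G+T)},\qquad S^0_t=e^{-t(K+T)}.
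$$
Then $e^{-tG}=e^{-tK}+F_t(\xi)$, and $K$ commutes with $T$.
By differentiating $S_{t-s}e^{-sG}e^{-sT}$ with respect to $s$, we find
\begin{equation}\label{eq:Duhamel}
S_t=S^0_t+F_t(\xi)e^{-tT}-\int_0^tS_{t-s}\,[T,F_s(\xi)]\,e^{-sT}\,ds .
\end{equation}
Since $T\ge0$, it follows from (i) first that $\sup_{t\le1}\|S_t\|\le2$, and then that $S_t=S^0_t+O(\eta)$ for $t\le1$.

\emph{Step 3.}
Let $\Omega\in\mathcal F_j$ be a unit vector spanning $\ker K$.
Let $\Pi$ be the orthogonal projection onto $\Omega$, tensored with the identity on the new modes.
It commutes with $T$, the $\xi_a$ and $S^0_t$.
Since $\Omega$ is an eigenvector of $P^{(j)}_aP^{(j)}_b$, the function $f_t(x)=\langle\Omega,F_t(x)\Omega\rangle$
is invariant under changing the signs of any two variables.
Hence $f_t=f_t^++f_t^-$, where $f_t^+$ is even in each variable, $f_t^-$ is odd in each variable, and $|f_t^\pm|\le\eta$.
By (ii) and (iii), we have
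$$
\Pi\,[T,F_s(\xi)]\,\Pi=\Pi\,[T,f_s^-(\xi)]=O(\eta/\Lambda).
$$
Replacing $S_{t-s}$ by $S^0_{t-s}$ in \eqref{eq:Duhamel} causes an error $O(\eta^2)$, which is $O(\eta/\Lambda)$. Therefore
$$
\Pi S_1\Pi=\big(1+f_1^+(\xi)\big)\Pi e^{-T}+O(\eta/\Lambda).
$$
Now put $\chi=\log(1+f^+_1(\xi))=O(\eta)$ and $c'=c(\xi)-\chi$.
By (iii), $c'$ is holomorphic on $\DD(\rho')$ and even in each variable.
By \eqref{eq:rec}, the semigroup $\tilde S_t=e^{-t(\HH_{j+1}(x)-c'(x))}$ equals $e^{-t\chi}S_t$.
Thus $\tilde S_t=S^0_t+O(\eta)$ for $t\le1$, and $\mathcal E=\tilde S_1-S^0_1$ satisfies
\begin{equation}\label{eq:error}
\mathcal E=O(\eta),\qquad \Pi\mathcal E\Pi=O(\eta/\Lambda).
\end{equation}

\emph{Step 4.}
Let $v$ be a unit vector, and put $v_n=\tilde S_nv$ and $Q=1-\Pi$. We have
$$
v_n-S^0_nv=\sum_{k<n}S^0_{n-1-k}\mathcal Ev_k,\qquad \|S^0_k\|\le1,\qquad \|S^0_kQ\|\le e^{-k}.
$$
Let $n\le\Lambda$, and suppose that $|v_k|\le2$ for $k<n$.
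Applying $Q$, we get $|Q(v_k-S^0_kv)|=O(\eta)$ for $k\le n$, and so $|Qv_k|\le e^{-k}+O(\eta)$.
Applying $\Pi$ and using \eqref{eq:error}, we get
$$
|\Pi(v_n-S^0_nv)|\le\sum_{k<n}\Big(O(\eta/\Lambda)+O(\eta)\big(e^{-k}+\eta\big)\Big)=O(\eta).
$$
In particular $|v_n|\le2$.
By induction, $\tilde S_n=S^0_n+O(\eta)$ for all integers $n\le\Lambda$.
Together with the estimate for $t\le1$, this proves the lemma.
\end{proof}

\subsection{Proofs of the criteria}

\begin{proof}[Proof of Proposition~\ref{prop:order}]
Put $\eta_j=e^{-2j}/(100C_0)$ and $\lambda=e^{-2}/(16C_0)$.
Since $d_{a,j}\ge\ep j^2-b_0$, there is a constant $C'=C'(M,\ep,b_0)$ such that
$$
q_{a,j}:=C'e^{-(1-\ep/4)d_{a,j}}\ge4\lambda^{-j}r_{a,j}.
$$
Since $(1-\ep/4)(1+\ep)\ge1+\ep/2$, there is $\beta=\beta(M,\ep,b_0)$ such that $\prod_aq_{a,j}\le\beta E_{j+1}$ for all $j$.
Choose $N$ with $\HH_N(0)=\HH$, take $\hat\rho_{a,j}$ from Lemma~\ref{lem:radii}, and put
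$\rho_{a,j}=\lambda^j\hat\rho_{a,j}$ and $h_*=\eta_0/(4\beta)$.

Let $e_j$ be the lowest eigenvalue of $\HH_j(0)$, and put $K_j=\HH_j(0)-e_j$.
We show by induction that $K_j$ is a reference operator and that $\HH_j$ is $\eta_j$-close to it on $\DD(\rho_{\cdot,j})$.
For $j=0$ this holds with $c=0$, because $|\HH_0(x)|\le h\beta$.

Assume the claim for $j$.
Lemma~\ref{lem:step} applies with $\rho'_a=\lambda^j\hat\rho_{a,j+1}/4$.
Hence $U_t(x)=e^{-t(\HH_{j+1}(x)-c'(x))}$ satisfies
\begin{equation}\label{eq:U}
\|U_t(x)-e^{-t(K_j+T)}\|\le C_0\eta_j\le1/100\qquad(x\in\DD(\rho'),\ t\le\tau_{j+1}).
\end{equation}
We have $U_t(0)=z_te^{-tK_{j+1}}$ for a scalar $z_t$, and comparison of norms gives $|z_t|\ge99/100$.
At $t=\tau_{j+1}$, all eigenvalues of $e^{-t(K_j+T)}$ but one are at most $e^{-2}$.
Comparing singular values, we see that all eigenvalues of $e^{-tK_{j+1}}$ but one are at most $e^{-1}$.
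So $K_{j+1}$ is a reference operator.

Next put $c''=c'-c'(0)+e_{j+1}$. The function
$$
e^{-t(\HH_{j+1}(x)-c''(x))}-e^{-tK_{j+1}}=z_t^{-1}\big(U_t(x)-U_t(0)\big)
$$
vanishes at $x=0$ and is bounded by $4C_0\eta_j$ on $\DD(\rho')$.
By the Schwarz lemma, it is bounded by $16\lambda C_0\eta_j=\eta_{j+1}$ on $\DD(4\lambda\rho')=\DD(\rho_{\cdot,j+1})$.
This completes the induction.

Let $\Omega_j$ be a unit vector spanning $\ker K_j$, extended by the vacuum of the remaining modes.
Apply \eqref{eq:U} with $x=0$ and $t=\tau_{j+1}$ to $\Omega_{j+1}$.
The component $v$ of $\Omega_{j+1}$ orthogonal to $\Omega_j$ then satisfies $\frac{99}{100}|v|\le e^{-2}|v|+C_0\eta_j$.
So, for a suitable choice of phases, $|\Omega_{j+1}-\Omega_j|\le4C_0\eta_j$.
Summing over $j$, we get $|\Omega_N-\Omega_0|\le1/4$.
Since $\Omega_0$ is the vacuum, it is fixed by $P_1$, and hence $\langle\Omega_N,P_1\Omega_N\rangle\ge1/2$.
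\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:disorder}]
Take $\hat\rho_{a,j}$ from Lemma~\ref{lem:radii}, and put
$$
\rho_{a,j}=4^{N-j}\hat\rho_{a,j},\qquad \eta_0=(e^2C_0)^{-N}/100,\qquad h_1=4^{-MN-1}\eta_0/\beta .
$$
For complex $h$ with $|h|<h_1$, the family $\HH_0$ is $\eta_0$-close to $0$ on $\DD(\rho_{\cdot,0})$.
Applying Lemma~\ref{lem:step} $N$ times, we see that $\HH_N$ is $\frac1{100}$-close to $\HH_N^{\mathrm{free}}$
on $\DD=\DD(\hat\rho_{\cdot,N})$.

The operator $e^{-\tau_N\HH_N^{\mathrm{free}}}$ is self-adjoint, has the simple eigenvalue $1$,
and has its other eigenvalues in $[0,e^{-2}]$.
Hence $\HH_N(x)$ has a unique eigenvalue $e(h,x)$ of smallest real part.
This eigenvalue is algebraically simple, and so it is holomorphic in $(h,x)$.
For $0\le t\le\tau_N$, the number $e^{-t(e(h,x)-c(x))}$ has modulus at least $\frac{99}{100}$ and lies within $\frac1{100}$ of $[0,1]$.
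By continuity in $t$, we have $|e(h,x)-c(x)|\le1/\tau_N$.

Changing the sign of one $x_a$ has the same effect on $e(h,x)$ as changing the sign of $h$, and it leaves $c$ unchanged.
Hence $\Delta(h,x)=e(-h,x)-e(h,x)$ is odd in $h$ and in each $x_a$, and $|\Delta|\le E_N$.
It follows that $\phi=\Delta/(hx_1\cdots x_M)$ is holomorphic.
Since $\prod_a\hat\rho_{a,N}=\beta E_N$, the maximum principle gives $|\phi|\le1/(h_1\beta)$.
First-order perturbation theory around the vacuum gives $\phi(0,x)=2$.
By the Schwarz lemma in $h$, we obtain
$$
|\phi(h,x)-2|\le3|h|/(h_1^2\beta).
$$
Choose $C_1$ so that $e^{-C_1N}\le(h_1\beta)^2/3$ for all $N\ge1$.
Then for $h=e^{-C_1N}/\beta$ and $x\in\DD$ we have $|\Delta(h,x)|\ge h|x_1\cdots x_M|$.

Let $X_a$ be the Pauli matrix $X$ of the last mode of arm $a$. As in \eqref{eq:rec},
$$
\HH=\HH_N(u_1X_1,\dots,u_MX_M)+T',\qquad 0\le T'\le M\omega,
$$
and $|u_a|\le r_{a,N-1}<\hat\rho_{a,N}$.
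On a joint eigenspace of the $X_a$, the lowest eigenvalue of the first term depends only on the value of $X_1\cdots X_M$.
Its two values differ by at least $h|u_1\cdots u_M|$.
Let $Q$ be the spectral projection of $X_1\cdots X_M$ corresponding to the higher value.
By the variational principle, a normalized ground state $\Psi$ of $\HH$ satisfies $h|u_1\cdots u_M|\,|Q\Psi|^2\le M\omega$.
Since $P_1$ anticommutes with $X_1\cdots X_M$, we have $|\langle\Psi,P_1\Psi\rangle|\le2|Q\Psi|$.
\end{proof}

\section{Brownian valleys and Charlier polynomials}

In this section we determine the persistence exponent that appears in Theorem~\ref{thm:main}.
Let $W_1,\dots,W_M$ be independent Brownian motions without drift, started at $0$, and put
\begin{equation}\label{eq:D}
t_a(\Gamma)=\inf\Big\{t: W_a(t)-\min_{s\le t}W_a(s)=\Gamma\Big\},\qquad
D_a(\Gamma)=-\min_{s\le t_a(\Gamma)}W_a(s).
\end{equation}
In the language of \cite{Fisher,Juhasz}, $\exp(-\sum_aD_a(\Gamma))$ is the effective field of the central cluster at the energy $e^{-\Gamma}$.
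The cluster survives as long as this field is smaller than the energy.

\begin{prop}\label{prop:persist}
For $M\ge1$ and $y>0$, the probability
$$
\PP\Big(\sum_{a=1}^MD_a(\Gamma)\ge y\Gamma\ \text{ for all }\Gamma\in[R,R']\Big)
$$
depends only on $R'/R$, and it equals $(R'/R)^{-\theta_M(y)+o(1)}$ as $R'/R\to\infty$.
\end{prop}

\begin{proof}
Index the excursions of $W_a$ above its running minimum by the depth $z$ of that minimum.
By It\^o's theorem \cite[Chapter~XII]{RY}, their heights $k$ form a Poisson process of intensity $dz\,k^{-2}dk$.
The number $D_a(\Gamma)$ is the first index of an excursion of height at least $\Gamma$.
So it is exponential with mean $\Gamma$.
As $\Gamma$ increases, $D_a$ jumps at rate $d\Gamma/\Gamma$, by an independent exponential amount with mean $\Gamma$.
Hence the right-continuous version of $Y(t)=e^{-t}\sum_aD_a(e^t)$ is a stationary Markov process with Gamma marginals and generator
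$$
\mathcal Gf(u)=-uf'(u)+M\int_0^\infty\big(f(u+z)-f(u)\big)e^{-z}\,dz .
$$
It moves downwards only continuously.
Let $\tau_y=\inf\{t\ge0:Y(t)\le y\}$. The probability in question is $\PP(\tau_y>t)$ with $t=\log(R'/R)$.

Put $\theta=\theta_M(y)$, $\partial=d/du$ and
$$
f_y(u)=(1-\partial)^Mu^\theta=u^\theta C_M(\theta;u).
$$
Integration by parts and the commutation relation of $u\partial$ with $\partial$ give
$$
\int_0^\infty f_y(u+z)e^{-z}dz=(1-\partial)^{M-1}u^\theta,\qquad
uf_y'=\theta f_y+M\partial(1-\partial)^{M-1}u^\theta .
$$
Therefore $\mathcal Gf_y=-\theta f_y$.
We have $f_y(y)=0$. For $u>y$ we have $\theta_M(u)>\theta$ by Appendix~A.3, and hence $f_y(u)>0$.
The function $f_y$ has polynomial growth, and the maximum of $Y$ on a bounded interval has all moments.
So Dynkin's formula applies and gives
\begin{equation}\label{eq:mart}
\EE\big[f_y(Y(t));\,\tau_y>t\big]=c_ye^{-\theta_M(y)t},\qquad c_y=\EE\big[f_y(Y(0));\,Y(0)>y\big]>0 .
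\end{equation}
By H\"older's inequality and stationarity, $\PP(\tau_y>t)\ge c(p,y)e^{-p\theta_M(y)t}$ for every $p>1$.
For $0<y'<y$, the function $f_{y'}$ is bounded below on $[y,\infty)$ by a positive constant.
So \eqref{eq:mart} for $y'$ gives $\PP(\tau_y>t)\le C(y',y)e^{-\theta_M(y')t}$.
Now let $p\downarrow1$ and $y'\uparrow y$.
\end{proof}

Note that $\theta_1(y)=y$.

\section{Proof of the main theorem}

In this section the disorder is critical, and $\ep\in(0,1/4)$ is fixed and will tend to $0$ at the end.
We write $V_a,A_a,d_a$ for the functions of Section~2.2 on arm $a$.
Constants may now depend on $\ep$ and on the disorder law, unless stated otherwise.
An event is called \emph{overwhelming} if its complement has probability $O(L^{-k})$ for every $k$.

\subsection{Comparison with Brownian motion}

Let $\sigma^2>0$ be the variance of $\log(h/J)$.
Multiplying the fields by $e^{-\delta}$, where $0\le\delta\le1$, subtracts $\delta n$ from $V_a(n)$.
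Put $\ell=(\log L)^2$.
By Appendix~A.2 and Definition~\ref{def:disorder}(a), we can construct independent Brownian motions $W_a$,
with variance $\sigma^2$ and drift $-\delta$, such that the following event is overwhelming, uniformly in $\delta$:
\begin{equation}\label{eq:coupling}
\begin{gathered}
|V_a(n)-W_a(t)|\le\ell\qquad(0\le t\le L^2,\ |n-t|\le1),\\
J_{a,n}\ge e^{-\ell}\quad(n\le L^2+1),\qquad e^{-\delta}h_0\ge e^{-\ell}.
\end{gathered}
\end{equation}
We define $t_a$ and $D_a$ by \eqref{eq:D}.

\begin{lemma}\label{lem:compare}
Suppose that $L$ is large, that \eqref{eq:coupling} holds, and that $t_a(\Gamma)\le L^2$. Then
$$
A_a(n)\le e^{2(\Gamma+4\ell)}\quad(n\le t_a(\Gamma)+1),\qquad d_a(\Gamma+4\ell)\ge D_a(\Gamma)-\ell .
$$
\end{lemma}

\begin{proof}
The sum $A_a(n)$ has at most $e^\ell$ terms, and each is at most $e^{2\ell}e^{2(\Gamma+2\ell)}$.
For the second inequality, take for $n$ the integer part of the time at which $W_a$ attains its minimum on $[0,t_a(\Gamma)]$.
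\end{proof}

\subsection{Lower bounds}

We begin with $\delta=0$. Apply Lemma~\ref{lem:compare} with $L=\lceil R^2\rceil$ and $\Gamma=R/2$.
Since $\PP(D_a(R/2)\ge5R)=e^{-10}$, there exists $R_0$ such that
\begin{equation}\label{eq:dyadic}
\PP\big(d_a(R)\ge4R\big)\ge e^{-11}\qquad(R\ge R_0).
\end{equation}
Put $R_1=L^\ep$ and $R_2=L^{1/2+\ep}$, and consider the events
\begin{align*}
\mathcal A_1&=\{d_a(\Gamma)\ge2\Gamma\text{ for all $a$ and }\Gamma\in[R_0,R_1]\},\\
\mathcal A_2&=\Big\{\sum\nolimits_ad_a(\Gamma)\ge(1+\ep)\Gamma\text{ for all }\Gamma\in[R_1,R_2]\Big\},\\
\mathcal A_3&=\{d_a(\Gamma)\ge\ep\Gamma\text{ for all $a$ and }\Gamma\in[R_1,R_2]\},\\
\mathcal A_4&=\{A_a(L)\le e^{2R_2}\text{ for all }a\},\\
\mathcal A_5&=\{h_0\le h_*(M,\ep,2R_0)\}.
\end{align*}
They are all increasing in the bonds and decreasing in the fields.

By \eqref{eq:dyadic} for $R=2^kR_0$ and the Harris inequality, $\PP(\mathcal A_1)\ge L^{-16M\ep+o(1)}$.
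By Appendix~A.2, the event $L\le t_a(R_2-4\ell)\le t_a(R_2)\le L^2$ is overwhelming.
So Lemma~\ref{lem:compare} gives $\PP(\mathcal A_4)\to1$.
The same lemma and Proposition~\ref{prop:persist}, applied on $[R_1/2,R_2]$ with the slopes $1+2\ep$ and $2\ep$, give
$$
\PP(\mathcal A_2)\ge L^{-\theta_M(1+2\ep)/2+o(1)},\qquad \PP(\mathcal A_3)\ge L^{-M\ep+o(1)}.
$$
Finally $\PP(\mathcal A_5)$ is a positive constant by Definition~\ref{def:disorder}(c).
Using the Harris inequality again, we obtain
\begin{equation}\label{eq:lower}
\PP(\mathcal A_1\cap\dots\cap\mathcal A_5)\ge L^{-\theta_M(1+2\ep)/2-17M\ep+o(1)}.
\end{equation}

On this event we apply Proposition~\ref{prop:order} with $b_0=2R_0$.
For $j^2\le R_2$ we take $d_{a,j}=d_a(j^2)$.
For $j^2>R_2$ we have $r_{a,j}=0$, and we take $d_{a,j}=\max\{d_a(j^2),2j^2\}$.
The hypotheses hold by Lemma~\ref{lem:modes}(1), so $m_L(0)\ge1/2$ by Proposition~\ref{prop:dual}.
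Letting $\ep\to0$ in \eqref{eq:lower}, we obtain the lower bound in Theorem~\ref{thm:main}(1).

Next let $\delta>0$ be small, and put $L=\lceil\delta^{-2}\rceil$.
In this paragraph a superscript $\delta$ marks the functions formed with the reduced fields. We have $d_a^\delta\ge d_a$.
Replace $\mathcal A_4$ by the event
$$
\mathcal A'_4=\{d^\delta_a(\Gamma)\ge2\Gamma\text{ for all $a$ and }\Gamma\ge R_2\},
$$
which has the same monotonicity. We claim that $\PP(\mathcal A_4')\to1$.
Let $R\ge R_2$ and $n=\lceil8R/\delta\rceil$, and note that $\delta R\ge R^\ep$.
Chebyshev's inequality gives
$$
\PP\big(V^\delta_a(n)>-4R\big)=O(R^{-\ep}).
$$
Since $\EE\exp(\delta\sigma^{-2}V_a^\delta(1))\le1$ for small $\delta$, we also have
$$
\PP\big(V^\delta_a(l)-V^\delta_a(k)>R/2\big)\le e^{-\delta R/(2\sigma^2)}\qquad(k\le l).
$$
Moreover $\PP(J^{-2}>e^{R/2})=O(e^{-sR/4})$ by Definition~\ref{def:disorder}(a), and $n=O(R^2)$.
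So, outside an event of probability $O(R^{-\ep})$, we have $A^\delta_a(n)\le n^2e^{3R/2}\le e^{2R}$, and hence $d^\delta_a(R)\ge4R$.
Summing over $R=2^kR_2$ proves the claim.

Thus \eqref{eq:lower} holds with $\mathcal A'_4$ in place of $\mathcal A_4$.
On the resulting event, Proposition~\ref{prop:order} applies with $d_{a,j}=d_a^\delta(j^2)$ to arms of any finite length.
Hence $m_\infty(\delta)\ge1/2$ there, and the lower bound in Theorem~\ref{thm:main}(2) follows.

\subsection{Upper bounds}

We shall show that
\begin{equation}\label{eq:upper}
\EE\,m_L(\delta)\le L^{-\theta_M/2+o(1)}\qquad\text{uniformly for }0\le\delta\le L^{-1/2}.
\end{equation}
This gives both upper bounds, because $m_\infty(\delta)\le m_L(\delta)$ for $L=\lfloor\delta^{-2}\rfloor$.
In this subsection $V_a,A_a,d_a$ are formed with the reduced fields. We put
$$
R_1=L^\ep,\qquad R_2=L^{1/2-\ep},\qquad \Phi(\Gamma)=\Gamma-\sum_aD_a(\Gamma).
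$$
Note that $\Phi(0)=0$, and that $\Phi(\Gamma')-\Phi(\Gamma)\le\Gamma'-\Gamma$ for $\Gamma\le\Gamma'$.

For $R\in[R_1,2R_2]$, put $w=R^{2/3}$.
For $i\ge1$, let $\Gamma_i$ be the least integer with $\Phi(\Gamma_i)\ge2iw$, or $\infty$ if there is none.
When $\Gamma_i$ is finite, we have
\begin{equation}\label{eq:record}
\Gamma_i\ge\Phi(\Gamma_i)\ge2w,\qquad \Gamma_{i+1}\ge\Gamma_i+w,\qquad
\Phi(\Gamma)\le\Phi(\Gamma_i)+1\quad(\Gamma\le\Gamma_i).
\end{equation}
We call $\Gamma_i$ \emph{quiet} if each $W_a$, after the time $t_a(\Gamma_i)$, rises by $w$ before it falls by $w$.

\begin{lemma}\label{lem:quiet}
Suppose that $L$ is large, that \eqref{eq:coupling} holds, and that $t_a(3R_2)\le L-1$ for all $a$.
If some $\Gamma_i\le R$ is quiet, then $m_L(\delta)\le e^{-w/4}$.
\end{lemma}

\begin{proof}
Write $\Gamma=\Gamma_i$ and $D_a=D_a(\Gamma)$. Note that $\ell=o(\sqrt R)$.
We shorten arm $a$ to the length $L_a=\lfloor t_a(\Gamma+w)\rfloor+1\le L$.
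By Appendix~A.1, this can only increase the magnetization.

Let $s_a$ be the time at which $W_a$ attains its minimum on $[0,t_a(\Gamma)]$, and put $b_a=\lfloor s_a\rfloor$.
Since $\Gamma$ is quiet and $\Gamma\ge2w$, the path $W_a$ has the following properties on $[0,t_a(\Gamma+w)]$.
Its minimum is $-D_a$, its final value is $-D_a+\Gamma+w$, and after the time $s_a$ it never falls by more than $\Gamma$.
As in Lemma~\ref{lem:compare}, both $A_a(b_a)$ and $A'_a(b_a)$ are therefore at most $e^{2(\Gamma+4\ell)}$.
By Lemma~\ref{lem:modes}(2), all modes of arm $a$ except the last have energy at least $e^{-\Gamma-4\ell}$.
The last one has energy at most $\omega$ and amplitude $u_a$, where
\begin{equation}\label{eq:last}
\omega=e^{-\Gamma-w+2\ell},\qquad |u_a|\ge e^{-D_a-2\ell}.
\end{equation}
Put $N=\lceil\sqrt{\Gamma+4\ell}\,\rceil$. Then $N=O(\sqrt R)$ and $N^2=\Gamma+O(\sqrt R)$.
So each arm has exactly one mode of energy below $E_N$.

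For $0\le j<N$, put $\Gamma^{(j)}=\max\{j^2-4\ell,0\}\le\Gamma$ and $q_{a,j}=3e^{\ell-D_a(\Gamma^{(j)})}$.
By Lemmas~\ref{lem:modes}(1) and \ref{lem:compare}, we have $q_{a,j}>r_{a,j}$.
By \eqref{eq:record},
$$
\prod_aq_{a,j}=3^Me^{M\ell+\Phi(\Gamma^{(j)})-\Gamma^{(j)}}\le\beta E_{j+1},
\qquad \beta=e^{\Phi(\Gamma)+C_2\sqrt R},
$$
for a suitable constant $C_2>0$.
The number $h=e^{-C_1N}/\beta$ is at most $e^{-2w}$, so it is smaller than the actual junction field.
Lowering the junction field to $h$ can again only increase the magnetization.
Now Propositions~\ref{prop:dual} and \ref{prop:disorder} and the bounds \eqref{eq:last} give
$$
m_L(\delta)^2\le\exp\Big(-\Gamma-w+\Phi(\Gamma)+\sum_aD_a+O(\sqrt R)\Big)=\exp\big(-w+O(\sqrt R)\big).
$$
Since $\sqrt R=o(w)$, the lemma follows.
\end{proof}

It remains to estimate how often the lemma fails to apply.
Let $\mathcal B$ be the event that $t_a(3R_2)>L-1$ for some $a$,
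or that no $R=2^kR_1\le2R_2$ admits a quiet $\Gamma_i\le R$.
It is determined by the paths $W_a$ on $[0,L]$.

First suppose that the $W_a$ have no drift.
Then the event that $t_a(3R_2)\le L-1$ for all $a$ is overwhelming.
By Proposition~\ref{prop:persist},
$$
\PP\big(\Phi(\Gamma)\le\ep\Gamma\text{ for all }\Gamma\in[R_1,R_2]\big)=L^{-(1/2-2\ep)\theta_M(1-\ep)+o(1)}.
$$
If instead $\Phi(\Gamma)>\ep\Gamma$ for some $\Gamma\in[R_1,R_2]$, choose $R=2^kR_1$ with $\Gamma\le R<2\Gamma$.
Then $\Gamma_i\le R$ for all $i\le I:=\lfloor\ep R^{1/3}/5\rfloor$.

Fix such an $R$, and reveal the paths $W_a$ up to the times $t_a(\Gamma)$ for $\Gamma=0,1,2,\dots$.
The $\Gamma_i$ are stopping times for this filtration.
By the strong Markov property, a finite $\Gamma_i$ is quiet with conditional probability $2^{-M}$.
Whether it is quiet is known at the times $t_a(\Gamma_i+w)$, and hence at the stage $\Gamma_{i+1}$ by \eqref{eq:record}.
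So the probability that $\Gamma_I\le R$ and none of $\Gamma_1,\dots,\Gamma_I$ is quiet is at most $(1-2^{-M})^I$.
This is smaller than any power of $1/L$, and there are $O(\log L)$ values of $R$. Hence
$$
\PP(\mathcal B)\le L^{-(1/2-2\ep)\theta_M(1-\ep)+o(1)}.
$$

For the drift $-\delta$ with $\delta^2L\le1$, the same bound holds with the exponent multiplied by $1-\ep$, by Appendix~A.2.
If $\mathcal B$ fails and \eqref{eq:coupling} holds, then Lemma~\ref{lem:quiet} gives $m_L(\delta)\le\exp(-L^{2\ep/3}/4)$.
Letting $\ep\to0$, we obtain \eqref{eq:upper}. This completes the proof of Theorem~\ref{thm:main}.
\qed

\begin{remark}
Condition (c) of Definition~\ref{def:disorder} was used only to ensure $\sigma^2>0$ and $\PP(\mathcal A_5)>0$.
So the upper bounds, and in particular $m_\infty(0)=0$, hold under (a) and (b) whenever $\log(h/J)$ is not constant.
We do not prove the matching lower bounds when the junction field is bounded away from $0$.
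Nor do we treat the random contact process, which is also considered in \cite{Juhasz}.
\end{remark}

\appendix
\section{Standard facts}

Here we state the results from the literature that were quoted in the proofs.

\subsection{Correlation inequalities}

The magnetization $m$ is nondecreasing in each bond, and nonincreasing in each field and in each length $L_a$.
Indeed, the Lie--Trotter formula represents $m$ as a limit of magnetizations of classical Ising ferromagnets.
In these models a transverse field becomes a coupling that decreases as the field increases,
and shortening an arm amounts to fixing spins to $+1$.
The assertion then follows from the Griffiths inequalities (see \cite{Ginibre}).

The Harris inequality \cite{Harris} states that increasing events for independent real random variables are positively correlated.
We apply it to the bonds and the negatives of the fields.

\subsection{Brownian estimates}

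Let $S_n$ be a centred random walk whose steps have variance $\sigma^2>0$ and a finite moment generating function near $0$.
By the theorem of Koml\'os, Major and Tusn\'ady \cite{KMT}, it can be coupled with a Brownian motion $W$ of variance $\sigma^2$ so that
$$
\PP\Big(\max_{k\le n}|S_k-W(k)|>C\log n+x\Big)\le Ce^{-cx}\qquad(x>0)
$$
for some constants $c,C>0$.

In the absence of drift, L\'evy's theorem shows that $t_a(\Gamma)$ has the law of the exit time of $W_a$ from $(-\Gamma,\Gamma)$. Hence
$$
\PP\big(t_a(\Gamma)>x\Gamma^2\big)+\PP\big(t_a(\Gamma)<\Gamma^2/x\big)\le Ce^{-cx}\qquad(x\ge1).
$$

If $\delta^2L\le1$, then the Cameron--Martin density of the drift $-\delta$ on $[0,L]$ has bounded moments of every order.
So, by H\"older's inequality, an event determined by $M$ paths on $[0,L]$ that has probability $p$ without drift
has probability at most $C_\ep p^{1-\ep}$ with this drift.
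See \cite{RY} for L\'evy's theorem and the Cameron--Martin formula.

\subsection{Zeros of Charlier polynomials}

The polynomials \eqref{eq:Charlier} are orthogonal in $\theta$ for the weights $y^k/k!$ on the nonnegative integers,
and $C_M(0;y)=1$ (see \cite[Chapter~6]{Ismail}).
Their zeros are therefore simple and positive, and depend continuously on $y$.
The logarithmic derivative $k/y$ of the weight with respect to $y$ is increasing in $k$.
Hence the zeros are strictly increasing in $y$, by Markov's theorem (see \cite[Section~7.1]{Ismail}).

\begin{thebibliography}{99}

\bibitem{BFS}
V.~Bach, J.~Fr\"ohlich and I.~M.~Sigal,
Renormalization group analysis of spectral problems in quantum field theory,
Adv. Math. {\bf 137} (1998), 205--298.

\bibitem{Bjornberg}
J.~E.~Bj\"ornberg,
Critical value of the quantum Ising model on star-like graphs,
arXiv:0812.3113.

\bibitem{Cardy}
J.~L.~Cardy,
The Ising model in a random boundary field,
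J. Phys. A {\bf 24} (1991), L1315.

\bibitem{Cheliotis}
D.~Cheliotis,
Diffusion in random environment and the renewal theorem,
Ann. Probab. {\bf 33} (2005), 1760--1781.

\bibitem{Devulder}
A.~Devulder,
Persistence of some additive functionals of Sinai's walk,
arXiv:1402.2267.

\bibitem{DGT}
H.~Duminil-Copin, C.~Garban and V.~Tassion,
Long-range order for critical Book-Ising and Book-percolation,
arXiv:2011.04644.

\bibitem{Fisher}
D.~S.~Fisher,
Critical behavior of random transverse-field Ising spin chains,
Phys. Rev. B {\bf 51} (1995), 6411--6461.

\bibitem{Ginibre}
J.~Ginibre,
General formulation of Griffiths' inequalities,
Comm. Math. Phys. {\bf 16} (1970), 310--328.

\bibitem{Harris}
T.~E.~Harris,
A lower bound for the critical probability in a certain percolation process,
Proc. Cambridge Philos. Soc. {\bf 56} (1960), 13--20.

\bibitem{IR}
F.~Igl\'oi and H.~Rieger,
Random transverse Ising spin chain and random walks,
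Phys. Rev. B {\bf 57} (1998), 11404.

\bibitem{ITB}
F.~Igl\'oi, L.~Turban and B.~Berche,
Critical behaviour at the junction of spin networks,
J. Phys. A {\bf 24} (1991), L1031.

\bibitem{Ismail}
M.~E.~H.~Ismail,
``Classical and Quantum Orthogonal Polynomials in One Variable'',
Cambridge Univ. Press, 2005.

\bibitem{Juhasz}
R.~Juh\'asz,
Critical behavior of models with infinite disorder at a star junction of chains,
J. Stat. Mech. (2014), no.~8; arXiv:1405.1257.

\bibitem{KMT}
J.~Koml\'os, P.~Major and G.~Tusn\'ady,
An approximation of partial sums of independent RV's, and the sample DF. II,
Z. Wahrsch. Verw. Gebiete {\bf 34} (1976), 33--58.

\bibitem{LSM}
E.~Lieb, T.~Schultz and D.~Mattis,
Two soluble models of an antiferromagnetic chain,
Ann. Physics {\bf 16} (1961), 407--466.

\bibitem{MW}
B.~M.~McCoy and T.~T.~Wu,
Theory of a two-dimensional Ising model with random impurities. I. Thermodynamics,
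Phys. Rev. {\bf 176} (1968), 631--643.

\bibitem{Monthus}
C.~Monthus,
Star junctions and watermelons of pure or random quantum Ising chains: finite-size properties of the energy gap at criticality,
arXiv:1504.06414.

\bibitem{Pizzo}
A.~Pizzo,
One-particle (improper) states in Nelson's massless model,
Ann. Henri Poincar\'e {\bf 4} (2003), 439--486.

\bibitem{RY}
D.~Revuz and M.~Yor,
``Continuous Martingales and Brownian Motion, 3rd edition'',
Springer, 1999.

\bibitem{Tsvelik}
A.~M.~Tsvelik,
Topological Kondo effect in star junctions of Ising magnetic chains. Exact solution,
arXiv:1402.4704.

\bibitem{Wilson}
K.~G.~Wilson,
The renormalization group: critical phenomena and the Kondo problem,
Rev. Modern Phys. {\bf 47} (1975), 773--840.

\end{thebibliography}
\end{document}
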